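\documentclass[aps,pra,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Classical spin models in a uniaxial random field: Exact criterion for random field induced order and its survival at arbitrarily strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nearest-neighbor XY and Heisenberg ferromagnets on $\Z^d$, $d\ge2$, in a quenched uniaxial random field with an arbitrary symmetric distribution, without a mean-field approximation. We prove that the XY model magnetizes transversally to the field at low temperature if and only if the modulus of the field, in units of the exchange constant, is smaller than $4d$ with positive probability. In particular, a Gaussian field of any strength $\epsilon$ leaves an ordered phase at positive temperature. For large $\epsilon$ we show that $\ln(1/T_c)$ is of order $\epsilon^{2/d}(\ln\epsilon)^{1-1/d}$. In the Heisenberg model, the same criterion decides the existence of transverse magnetization for $d\ge3$. When it holds in $d=2$, the random field induces a phase with algebraically decaying correlations.
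\end{abstract}

\maketitle

\section{Introduction}

Quenched random fields usually work against order. If their distribution shares the continuous symmetry of a ferromagnet, they remove its magnetization in dimensions $d\le4$, however weak they are \cite{IM}. A random field confined to one axis behaves differently. It makes the transverse directions favorable, and it can magnetize the two-dimensional XY model, which has no magnetization on its own \cite{Mermin}. This is known as random field induced order \cite{Aharony,MP,Wehr}.

Bera, Rakshit, Lewenstein, Sen(De), Sen and Wehr \cite{Bera} examined the effect for $n$-component spins in the mean-field approximation. They found transverse and parallel solutions and computed their critical temperatures to second order in the disorder strength $\epsilon$. Three questions arise. Does the transverse order exist on the lattice? How much disorder can it withstand? How does its critical temperature behave when $\epsilon$ is not small?

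The rigorous results at positive temperature concern weak fields. Crawford proved ordering of the XY model with a Kac interaction \cite{CrKac}, and then with nearest-neighbor interaction in $d=3$ \cite{Cr3}. Crawford and Ruszel treated $d=2$ \cite{CR}. These nearest-neighbor theorems assume a Gaussian field with small $\epsilon$ and use a multiscale contour analysis. Ref.~\cite{CrLetter} leaves $d\ge4$ open. It also conjectures that the Heisenberg model in a uniaxial random field orders for $d\ge3$ and has a Kosterlitz--Thouless phase for $d=2$. At strong disorder, the expectation expressed in the recent work of Yuan and Crawford \cite{YC} is that the single-layer XY model in a uniaxial random field has a finite threshold, beyond which it orders at no positive temperature.

In this paper we determine exactly which symmetric field distributions give order, for XY spins in all dimensions $d\ge2$ and for Heisenberg spins in all $d\ge3$. For the bimodal field $\pm\epsilon$ there is a threshold, equal to $4d$, which is twice the mean-field value. For the Gaussian field there is none, and we find the order of magnitude of $\ln(1/T_c)$ as $\epsilon\to\infty$. We also prove the conjectured quasi-long-range order of the two-dimensional Heisenberg model. This order is induced by the field, since the pure model is now known to have exponential decay at all temperatures \cite{DHY}. An anisotropic exchange is known to have a similar effect \cite{GM}.

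The mechanism is simple. Certain rare patches of the field make every configuration of spins along the field axis unstable. The spins in such a patch tilt, and the tilt spreads to the other sites, with an exponentially small but nonzero amplitude. At low enough temperature this suffices to align the transverse components.

Rare-region pictures of this kind are not new. Feldman \cite{Feldman} studied ground states in strong uniaxial fields. As we recall that work, it attributes the zero-temperature transition to rare chessboard-like regions, and we claim no priority for that mechanism or for the value of the threshold at $T=0$. Related ideas appear for classical spin models of disordered superfluids \cite{MHL} and for smeared transitions \cite{Vojta}. We also use embedded Ising and XY spins \cite{Wolff,DG}, local Ward identities \cite{AS}, and, for Heisenberg spins, a theorem of Dario and Garban \cite{DG}. The new step is an estimate on the tilt at positive temperature that is uniform in the surrounding spins. It replaces the contour analysis.

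Sec.~\ref{model} defines the model and solves its mean-field version for comparison. Sec.~\ref{xy} establishes the criterion for the XY model. Sec.~\ref{scaling} derives the scaling of the critical temperature, and Sec.~\ref{heis} treats Heisenberg spins. Appendix~\ref{standard} states the standard inequalities that we use.

\section{The model and its mean field limit}
\label{model}

\subsection{Hamiltonian and quenched averaging}

Each site of $\Z^d$, $d\ge2$, carries a unit vector $\vec\sigma_i=(x_i,y_i)\in\mathbb R^{n-1}\times\mathbb R$. Outside a finite set $\Lambda$ we fix $\vec\sigma_j=(\hat e,0)$, where $\hat e$ is a transverse unit vector. The Hamiltonian is
\begin{equation}
H=-\sum_{\av{ij}}\vec\sigma_i\cdot\vec\sigma_j-\sum_{i\in\Lambda}h_iy_i ,
\end{equation}
where the first sum runs over nearest-neighbor bonds touching $\Lambda$. The fields $h_i$ are independent copies of a symmetric random variable $h$ that is not almost surely zero. No moments are assumed.

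Thermal expectations and probabilities at inverse temperature $\beta=1/T$ are written $\av{\cdot}$ and $\Prob$. Those over the disorder are written $\Av$ and $\PP$. We put
\[
X_i=x_i\cdot\hat e,\qquad m_i=\av{X_i}.
\]
The system \emph{magnetizes} if $\Av\,m_i$ is bounded below by a positive constant, uniformly in $\Lambda$ and $i$. It \emph{does not magnetize} if $|\Lambda|^{-1}\sum_{i\in\Lambda}\Av\,m_i\to0$ along growing cubes.

\subsection{Mean field solution at arbitrary disorder}

The mean-field equation of Ref.~\cite{Bera}, with coupling $J=2d$, is the stationarity condition for
\begin{equation}
f(\vec m)=\frac J2|\vec m|^2-\frac1\beta\Av\Big[g\big(\beta^2(J^2|\vec m|^2+h^2+2Jh\,m_y)\big)-g(\beta^2h^2)\Big].
\end{equation}
Here $g(t^2)=\ln\int e^{t\sigma_y}d\vec\sigma=\sum_k\ln(1+t^2/j_k^2)$, where $j_k$ are the positive zeros of the Bessel function of order $n/2-1$. Thus $g$ is strictly concave.

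Pairing $h$ with $-h$ shows that, at fixed $|\vec m|$, the function $f$ is minimal exactly when $m_y=0$. The parallel solutions are therefore never equilibrium states. On the plane $m_y=0$, $f$ is convex in $|\vec m|^2$, so its minimizer is nonzero if and only if
\begin{equation}
J\,\Av\!\left[\frac{\Phi(\beta|h|)}{|h|}\right]>1,\qquad \Phi(t)=2tg'(t^2)=\frac{I_{n/2}(t)}{I_{n/2-1}(t)} .
\label{mf}
\end{equation}
Expanding Eq.~(\ref{mf}) to second order in the field gives the transverse critical point of Ref.~\cite{Bera}. As $\beta\to\infty$, the left side increases to $J\,\Av|h|^{-1}$, so the threshold for $h=\pm\epsilon$ is $\epsilon=2d$. For a Gaussian of variance $\epsilon^2$ and $\beta\epsilon\ge1$, the average equals $\sqrt{2/\pi}\,\epsilon^{-1}[\ln(\beta\epsilon)+O(1)]$. Hence $\ln\beta_c\simeq\sqrt{\pi/2}\,\epsilon/J$ at large $\epsilon$.

These formulas serve only as a benchmark. Mean-field treatments go back to Ref.~\cite{Aharony}; see also Ref.~\cite{Collet} for the bimodal case.

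\section{Ferromagnetic XY model in a random field}
\label{xy}

\begin{theorem}\label{T1}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] If $\PP(|h|<4d)>0$, the XY model ($n=2$) magnetizes for all sufficiently large $\beta$.
\item[(b)] If $\PP(|h|<4d)=0$, then for every $n\ge2$ and every $\beta<\infty$ the system does not magnetize.
\end{enumerate}
\end{theorem}

The four lemmas below are proved for both $n=2$ and $n=3$, since they are needed again in Sec.~\ref{heis}.

\subsection{Separating the tilt from the transverse direction}

Write $y_i=\cos\phi_i$ and $x_i=r_is_i$, where $\phi_i\in[0,\pi]$, $r_i=\sin\phi_i$ is the \emph{tilt}, and $s_i$ is a unit vector in $\mathbb R^{n-1}$. Outside $\Lambda$ we have $r_j=1$ and $s_j=\hat e$. Then
\begin{align}
\beta H&=\beta E(\phi)+\sum_{\av{ij}}K_{ij}(1-s_i\cdot s_j),\qquad K_{ij}=\beta r_ir_j,\\
E(\phi)&=-\sum_{\av{ij}}\cos(\phi_i-\phi_j)-\sum_{i\in\Lambda}h_i\cos\phi_i .
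\end{align}
Given $\phi$, the $s_i$ form an Ising ferromagnet if $n=2$ and an XY ferromagnet if $n=3$. We denote its expectation by $\av{\cdot}_\phi$. The law of $\phi$ is proportional to
\[
e^{-\beta E(\phi)}W(\phi)\prod_i\nu(d\phi_i),\qquad W(\phi)=\int e^{-\sum K_{ij}(1-s_i\cdot s_j)}\prod_i ds_i .
\]
Here $\nu=d\phi/\pi$ for $n=2$ and $\nu=\frac12\sin\phi\,d\phi$ for $n=3$.

For $A\subset\Lambda$, let $\Delta_A(\phi)\ge0$ be the largest amount by which $E$ can be lowered by changing $\phi$ on $A$. The first lemma says that $W$ cannot compete with this energy.

\begin{lemma}\label{laplace}
Let $\beta\ge1$, let $|h_i|\le M$ on $A$, and put $D=M+2d$ and $\Theta=e(\pi\beta D)^2(36\beta)^d$. For all values of $\phi$ outside $A$ and all $t>0$,
\begin{equation}
\Prob\big(\Delta_A\ge t\mid\phi_{A^c}\big)\le\Theta^{|A|}e^{-\beta t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W_A$ be $W$ with the bonds touching $A$ removed. It does not depend on $\phi_A$, and $W\le W_A$. Restore these bonds one at a time. Each multiplies $W_A$ by a ferromagnetic expectation of $e^{-K(1-s_i\cdot s_j)}$ with $K\le\beta$.

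For Ising spins this expectation is at least $1/2$. For XY spins the function has nonnegative Fourier coefficients, so by Ginibre's inequality its expectation is at least the constant coefficient,
\[
\frac1\pi\int_0^\pi e^{-K(1-\cos\theta)}d\theta\ge\frac1\pi\int_0^{\beta^{-1/2}}e^{-\beta\theta^2/2}d\theta\ge\frac1{6\sqrt\beta}.
\]
There are at most $2d|A|$ bonds to restore, so $W\ge(36\beta)^{-d|A|}W_A$.

Let $E_0$ be the minimum of $E$ over $\phi_A$. The weight of the event $\Delta_A\ge t$ is at most $W_Ae^{-\beta(E_0+t)}$. To bound the normalization from below, restrict each $\phi_i$ to an interval of length $1/(\beta D)$ containing its minimizing value. Each interval has $\nu$-measure at least $(\pi\beta D)^{-2}$. Since $|\partial E/\partial\phi_i|\le D$, we have $\beta E\le\beta E_0+|A|$ on the product of the intervals. The ratio of the two bounds gives the claim.
\end{proof}

\subsection{Patches in which the spins must tilt}

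Let $S$ be a finite set. Suppose that $y_i=\pm1$ on $S$ and $y_j\in[-1,1]$ elsewhere. The stability of this configuration against tilting is governed by
\begin{equation}
q(u)=\sum_{i\in S}\lambda_iu_i^2-2\sum_{\av{ij}\subset S}u_iu_j,\qquad \lambda_i=y_i\Big(h_i+\sum_{j\sim i}y_j\Big).
\end{equation}
For $0<\kappa\le1$, call $S$ a \emph{$\kappa$-seed} if for every such $y$ there is $u\in[0,1]^S$ with $q(u)\le-\kappa$. This is a property of the fields on $S$ alone.

A Taylor expansion, given in Appendix~\ref{taylor}, shows that if $S\subset\Lambda$ is a $\kappa$-seed with $|h_i|\le M$, then
\begin{equation}
\max_{i\in S}r_i\le\delta_0:=\frac{\kappa^2}{32D^2|S|^2}\quad\Longrightarrow\quad\Delta_S\ge\delta_0 .
\label{gap}
\end{equation}

\begin{lemma}\label{seeds}
If $\PP(|h|<4d)>0$, some finite set is a $1$-seed with positive probability.
\end{lemma}

\begin{proof}
\emph{Case I: the support of $|h|$ contains a point $a\in(0,4d)$.} Put $\xi=a/(4d)$, $\xi_*=\min\{\xi^2,(1-\xi)^3\}$ and $\tau_i=(-1)^{i_1+\dots+i_d}$. Let $S$ be a cube of side $L$. With positive probability, $|h_i-a\tau_i|\le\xi_*$ throughout $S$.

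Given $y$, set $z_i=\tau_iy_i$ and $u_i=(1-\xi z_i)/2$. Share the term $az_iu_i^2$ equally among the $2d$ bonds at $i$. Since $y_iy_j=-z_iz_j$ for neighbors in $S$, a bond inside $S$ contributes to $q$ the amount
\begin{equation}
-z_iz_j(u_i^2+u_j^2)-2u_iu_j+2\xi(z_iu_i^2+z_ju_j^2)=
\begin{cases}-\xi^2,&z_i=-z_j,\\-(1-\xi)^3,&z_i=z_j=1,\\-(1+\xi)^3,&z_i=z_j=-1.\end{cases}
\end{equation}
A bond leaving $S$ contributes at most $3$, and the deviation of $h_i$ from $a\tau_i$ contributes at most $\xi_*$ per site. Thus
\[
q(u)\le-\xi_*\,dL^{d-1}(L-1)+6dL^{d-1}+\xi_*L^d,
\]
which is below $-1$ for large $L$.

\emph{Case II: there is no such point.} Then $\PP(h=0)>0$, and $\PP(4d\le h\le M_0)>0$ for some $M_0$. Let $S$ consist of three consecutive layers, each a $(d-1)$-dimensional cube of side $L$. Require the fields to lie in $[4d,M_0]$ on the top layer, to vanish on the middle layer, and to lie in $[-M_0,-4d]$ on the bottom layer.

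If a spin in an outer layer opposes its field, then $\lambda_i\le-2d$, and we take $u$ to be the indicator of that site. Otherwise take $u=1$ on the middle layer and $u=v:=1/(M_0+2d)$ on the outer layers.

For a middle site, the contributions of its two vertical neighbors to $\lambda_i$ cancel. A bond within the middle layer contributes $2y_iy_j-2\le0$, and a bond leaving that layer sideways contributes at most $1$. Each outer site contributes $\lambda_iv^2\le v$, and its vertical bond in $S$ contributes $-2v$. The remaining terms are negative. Hence $q(u)\le-2vL^{d-1}+2(d-1)L^{d-2}\le-1$ for large $L$.
\end{proof}

\subsection{Spreading of the tilt}

Partition $\Z^d$ into cubic blocks of side $\ell$.

\begin{lemma}\label{spread}
Let a block $B$ contain a $\kappa$-seed $S$, let $|h_i|\le M$ on $B$, and put $\delta=\delta_0(2D)^{-d\ell}$. For $\beta\ge1$ and all values of $\phi$ outside $B$,
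\begin{equation}
\Prob\Big(\min_{i\in B}r_i<\delta\,\Big|\,\phi_{B^c}\Big)\le\zeta:=\big(\Theta^{|S|}+\ell^d\Theta\big)e^{-\beta\delta^2/(8D)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{laplace}, the following holds with conditional probability at least $1-\zeta$: $\Delta_{\{i\}}<\delta^2/(8D)$ for all $i\in B\cap\Lambda$, and $\Delta_S<\delta_0$ if $S\subset\Lambda$. We work on this event. Some site of $S$ has tilt at least $\delta_0$. This follows from Eq.~(\ref{gap}) if $S\subset\Lambda$, and from the boundary condition otherwise.

Suppose that $i\in B\cap\Lambda$ has a neighbor with tilt at least $t\ge\delta$. As a function of the unit vector $(r_i,y_i)$, the energy $E$ is a constant minus $\vec p\cdot(r_i,y_i)$, where
\[
\vec p=\Big(\sum_{j\sim i}r_j,\ h_i+\sum_{j\sim i}y_j\Big),\qquad p_1\ge t,\qquad|\vec p|\le D .
\]
If $r_i<t/(2D)$, then $r_i<p_1/(2|\vec p|)$, and
\[
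\Delta_{\{i\}}=\frac{|\vec p|}2\Big|(r_i,y_i)-\frac{\vec p}{|\vec p|}\Big|^2\ge\frac{p_1^2}{8|\vec p|}\ge\frac{\delta^2}{8D},
\]
a contradiction. So $r_i\ge t/(2D)$, and this is trivially true for $i\notin\Lambda$. Any two sites of $B$ are joined within $B$ by fewer than $d\ell$ steps, which proves the lemma.
\end{proof}

Call a block \emph{active} if it satisfies the hypotheses of Lemma~\ref{spread} with a seed of prescribed shape, and \emph{tilted} if $r_i\ge\delta$ throughout it. Active blocks occur independently. Given the fields, reveal the state of the blocks one at a time. By Lemma~\ref{spread}, each active block is tilted with conditional probability at least $1-\zeta$. After averaging over the fields, the set of tilted blocks therefore stochastically dominates an independent block process with failure probability at most
\begin{equation}
\PP(B\text{ is not active})+\zeta .
\label{fail}
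\end{equation}

\subsection{Spontaneous magnetization}

We now compare the system with a site-diluted ferromagnet. The comparison works because a block fails to contain a seed with a probability that is exponentially small in its volume, while isolating it by vacancies has only a surface cost.

\begin{lemma}\label{couple}
Let $\PP(|h|<4d)>0$ and $p\in(0,1)$. There are $\ell$, $\delta>0$ and $\beta_1$ with the following property. For all $\beta\ge\beta_1$ and all $\Lambda$, the pair $(h,\phi)$ can be coupled with Bernoulli site percolation of density $p$ so that $r_i\ge\delta$ on every open cluster that is not contained in a single block.
\end{lemma}

\begin{proof}
Let $\alpha=(1-p)^{2d\ell^{d-1}}$. The seed of Lemma~\ref{seeds} fits into a cube of some side $L$ and occurs with some probability $\rho>0$. A block contains no such seed with probability at most $(1-\rho)^{\lfloor\ell/L\rfloor^d}$. Choose $\ell$ so that this is at most $\alpha/3$. Next choose $M$ so that $\PP(\max_B|h_i|>M)\le\alpha/3$. Finally choose $\beta_1$ so that $\zeta\le\alpha/3$ for $\beta\ge\beta_1$. The quantity (\ref{fail}) is then at most $\alpha$.

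In site percolation, the events that all surface sites of a block are closed are independent and have probability at least $\alpha$. We may thus couple the two models so that every untilted block has a closed surface. A cluster that is not contained in one block meets the surface of each block it visits. It therefore visits only tilted blocks.
\end{proof}

Let $\mu(p,K)$ be the disorder-averaged spontaneous magnetization of the spins $s_i$ on site percolation of density $p$ with coupling $K$. It is the decreasing infinite-volume limit with boundary value $\hat e$, and finite clusters do not contribute to it. On an infinite cluster, Lemma~\ref{couple} gives $r_i\ge\delta$ and $K_{ij}\ge\beta\delta^2$. Since $m_i=\av{r_i\av{s_i\cdot\hat e}_\phi}$, positivity and monotonicity in the couplings imply
\begin{equation}
\Av\,m_i\ge\delta\,\mu(p,\beta\delta^2).
\label{compare}
\end{equation}
For $n=2$, the random-cluster representation bounds $\mu(p,K)$ below by the percolation probability of independent site-bond percolation with parameters $p$ and $\tanh K$. For $d\ge2$ this is positive when both parameters are close to $1$. Fixing such a $p$ and then taking $\beta$ large proves Theorem~\ref{T1}(a).

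\subsection{Absence of magnetization above the threshold}

Let $n\ge2$ be arbitrary. Given the other spins, the mean of $\vec\sigma_i$ is parallel to its local field. Hence, for every bounded function $F$ of the other spins,
\begin{equation}
\av{FX_ib_i}=\sum_{j\sim i}\av{Fy_iX_j},\qquad b_i=h_i+\sum_{j\sim i}y_j .
\label{ward}
\end{equation}
Given everything except the signs of the $X_j$, these signs form an Ising ferromagnet with plus boundary condition. Thus $\av{X_jG(y)}\ge0$ for every $G\ge0$.

Assume $|h_i|\ge4d$ and take $F=\mathrm{sgn}\,h_i$, so that $Fb_i\ge2d$. Fix $t\in(0,1)$ and let $\pi_i=\Prob(|y_i|>1-t)$. Using $|y_i|\le1-t+t\one(|y_i|>1-t)$, we obtain
\[
2d\,m_i\le\sum_{j\sim i}\av{|y_i|X_j}\le(1-t)\sum_{j\sim i}m_j+2d\,t\,\pi_i .
\]
Let $N_\partial$ be the number of bonds leaving $\Lambda$. Summing over $i\in\Lambda$ gives
\begin{equation}
\sum_{i\in\Lambda}m_i\le\frac{N_\partial}{2d\,t}+\sum_{i\in\Lambda}\pi_i .
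\end{equation}
The conditional density of $\vec\sigma_i$ with respect to the uniform measure is at most $e^{2\beta(|h_i|+2d)}$. By dominated convergence, $\Av\,\pi_i\to0$ as $t\to0$, uniformly in $\Lambda$ and $i$. Divide by $|\Lambda|$, average, and let first $\Lambda$ grow and then $t\to0$. This proves Theorem~\ref{T1}(b), including the marginal case $h=\pm4d$.

\section{Scaling of the critical temperature at strong disorder}
\label{scaling}

In this section $n=2$ and $h$ is Gaussian with variance $\epsilon^2$. Constants $c,C,C_1,C_2$ are positive and depend only on $d$.

\begin{theorem}\label{T2}
For all sufficiently large $\epsilon$, the XY model
\begin{align*}
\text{magnetizes if}\quad&\ln\beta\ge C\,\epsilon^{2/d}(\ln\epsilon)^{1-1/d},\\
\text{does not magnetize if}\quad&\ln\beta\le c\,\epsilon^{2/d}(\ln\epsilon)^{1-1/d}.
\end{align*}
\end{theorem}

No monotonicity in $\beta$ is assumed: every transition between these two behaviors lies between the two bounds. The scale in the theorem is $R\ln\epsilon$, where
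\[
R=(\epsilon^2/\ln\epsilon)^{1/d}
\]
will turn out to be the spacing between seeds.

\subsection{The ordered side}

Let $S$ consist of a site $i$ and its $2d$ neighbors, and single out one neighbor $j$. Suppose that
\begin{equation}
2d+1\le h_k\le\epsilon\quad\text{for all }k\sim i,\qquad|h_i+2d|\le\frac1{4h_j}.
\label{star}
\end{equation}
If some neighbor has $y_k=-1$, then $\lambda_k\le-1$. Otherwise $\lambda_i\le1/(4h_j)$ and $\lambda_j\le2h_j$. Taking $u_i=1$, $u_j=1/(2h_j)$ and $u=0$ elsewhere then gives $q\le-1/(4h_j)$. So $S$ is a $\kappa$-seed with $\kappa=1/(4\epsilon)$. The probability of (\ref{star}) is at least
\[
\frac c{\epsilon^2}\int_{2d+1}^\epsilon\frac{dh_j}{h_j}\ge c'R^{-d},
\]
with $c'>0$ depending only on $d$.

Take $\ell=\lceil A R\rceil$ and $M=\epsilon^2$, where $A$ is a large constant. A block is inactive with probability at most $e^{-cA^d}+o(1)$ as $\epsilon\to\infty$. Lemma~\ref{spread} applies with $\delta\ge\epsilon^{-C_1\ell}$. If $\beta\ge\epsilon^{C_2\ell}$ with $C_2$ large, then $\beta\delta^2/(8D)\ge\sqrt\beta$, $\Theta\le\beta^{d+3}$ and $\ell^d\le\beta$. Hence $\zeta=o(1)$ uniformly in such $\beta$, and (\ref{fail}) is as small as we wish.

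Given $\phi$, the random-cluster bonds in the union of the tilted blocks dominate independent bonds that are closed with probability at most $2e^{-2\sqrt\beta}$. Bonds not touching $\Lambda$ count as open. Join corresponding corners of adjacent tilted blocks by straight segments of $\ell$ bonds. These segments share no bonds, and each is open with probability $1-o(1)$. We obtain site-bond percolation on the block lattice with both parameters close to $1$.

A given site of a tilted block is joined to the corner of its block with probability $1-o(1)$. Therefore, with probability at least $1/2$, the site $i$ lies in a tilted block and is connected to $\Lambda^c$. This gives $\Av\,m_i\ge\delta/2$, which is the first half of Theorem~\ref{T2}.

\subsection{A local inequality}

For the second half we use the joint law of the spins and the random-cluster bonds, in which $m_i\le\Prob(i\leftrightarrow\Lambda^c)$. Let $V\subset\Lambda$ be a cube with outer boundary $\partial V$. Condition on $\phi$ outside $V$ and on the bonds that do not touch $V$, but \emph{not} on the signs $s_j$. A prime will denote this conditional law.

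Under this law, the spins in $V$ keep their original interactions, so Eq.~(\ref{ward}) holds for $i\in V$. Given also $\phi_V$, the signs still form an Ising ferromagnet, with couplings $0$ or $\infty$ on the bonds not touching $V$. Define
\begin{equation}
U_i=\sum_{k\in\partial V}\av{s_kx_i}',\qquad0\le U_i\le|\partial V| .
\end{equation}
Let $\gamma_i$ be the distance from $h_i$ to the set of integers in $[-2d,2d]$. It is almost surely positive.

\begin{lemma}\label{local}
For all $\beta$ and all $i\in V$,
\begin{equation}
U_i\le w_i\max_{j\sim i}U_j,\qquad w_i=\frac{2d(8d+2)}{\gamma_i}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $k\in\partial V$. If $i\leftrightarrow k$, then some bond $\av{ij}$ is open and $j\leftrightarrow k$ without using it. Given the other bonds, $\av{ij}$ is open with probability at most $2K_{ij}\le2\beta r_j$. Hence
\begin{equation}
\av{s_ks_i}'_\phi\le2\beta\sum_{j\sim i}r_j\av{s_ks_j}'_\phi .
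\label{simon}
\end{equation}

Apply Eq.~(\ref{ward}) with $F=s_kb_i^{-1}\one(|b_i|\ge\gamma_i/2)$. Since $\av{s_ks_j}'_\phi\ge0$,
\begin{equation}
\av{s_kx_i\one(|b_i|\ge\gamma_i/2)}'\le\frac2{\gamma_i}\sum_{j\sim i}\av{s_kx_j}' .
\label{part1}
\end{equation}

Now suppose $|b_i|<\gamma_i/2$. Replacing each neighboring $y_j$ by its sign would make $|b_i|$ at least $\gamma_i$. So some neighbor satisfies $r_j^2\ge1-|y_j|>\gamma_i/(4d)$. We claim that
\begin{equation}
r_i\av{s_ks_i}'_\phi\le\frac{8d}{\gamma_i}\sum_{j\sim i}r_j\av{s_ks_j}'_\phi .
\label{part2}
\end{equation}
For $\beta<1$ this follows from Eq.~(\ref{simon}), because $\gamma_i<4d$. For $\beta\ge1$, Griffiths' inequalities give $\av{s_ks_j}'_\phi\ge\av{s_ks_i}'_\phi\tanh K_{ij}$ for the neighbor just found. Using $\coth K\le1+1/K$, we get
\[
r_i\av{s_ks_i}'_\phi\le\Big(r_i+\frac1{\beta r_j}\Big)\av{s_ks_j}'_\phi\le\frac2{r_j^2}\,r_j\av{s_ks_j}'_\phi ,
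\]
which implies Eq.~(\ref{part2}). Average Eq.~(\ref{part2}) over the event $|b_i|<\gamma_i/2$, add Eq.~(\ref{part1}), and sum over $k$.
\end{proof}

\subsection{The disordered side}

Take blocks of side $\ell=\lfloor aR\rfloor$, where $a$ is a small constant, and let $V(B)$ be the cube of side $3\ell$ concentric with $B$. Call $B$ \emph{inert} if
\begin{enumerate}
\item[(i)] $w_iw_j\le1/2$ for every bond in $V(B)$, and
\item[(ii)] the product of the $w_i$ along every self-avoiding path of $N\ge\ell$ sites in $V(B)$ is at most $\epsilon^{-N/2}$.
\end{enumerate}
The $\gamma_i$ are independent, with density at most $C/\epsilon$. Consequently
\[
\PP(w_iw_j>1/2)\le\Av\min\Big\{1,\frac C{\epsilon\gamma_j}\Big\}\le\frac{C\ln\epsilon}{\epsilon^2},\qquad\Av\,w_i^{1/2}\le C\epsilon^{-1/2}.
\]
Union bounds, with Markov's inequality for (ii), give
\begin{equation}
\PP(B\text{ is not inert})\le Ca^d+(3\ell)^d\sum_{N\ge\ell}(C\epsilon^{-1/4})^N=Ca^d+o(1).
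\end{equation}

Let $B$ be inert and $V=V(B)\subset\Lambda$. Start at a site $j$ within distance $1$ of $B$, and repeatedly step to the neighbor with the largest $U$, breaking ties by a fixed rule. If this walk revisits a site, it stays in $V$ forever. Lemma~\ref{local} and (i) then give $U_j=0$. Otherwise it is self-avoiding and visits at least $\ell$ sites of $V$ before reaching $\partial V$. Lemma~\ref{local} and (ii) then give $U_j\le\epsilon^{-\ell/2}|\partial V|$.

Call $B$ \emph{crossed} if open bonds touching $V$ connect it to $\partial V$. By Eq.~(\ref{simon}), whenever $\beta\le\epsilon^{\ell/4}$,
\begin{equation}
\Prob'(B\text{ is crossed})\le\sum_{i\in B}\sum_{k\in\partial V}\av{s_ks_i}'\le2\beta\sum_{i\in B}\sum_{j\sim i}U_j\le C\ell^{2d}\epsilon^{-\ell/4}=o(1).
\label{cross}
\end{equation}
This bound is uniform in the conditioning.

Suppose that $i\leftrightarrow\Lambda^c$ and that the $\ell^\infty$ distance from $i$ to $\Lambda^c$ exceeds $(N+2)\ell$. Then a self-avoiding path of $N$ crossed blocks, all with $V(B)\subset\Lambda$, starts at the block of $i$. There are at most $(2d)^N$ candidate paths.

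In each path, at least $N/4^d$ blocks have block coordinates that agree modulo $4$. Their cubes $V(B)$ are disjoint, and no bond touches two of them. We can therefore apply Eq.~(\ref{cross}) to them successively and then average over their independent fields. This yields
\begin{equation}
\Av\,m_i\le(2d)^N\big(Ca^d+o(1)\big)^{N/4^d}\le2^{-N}
\end{equation}
for small $a$ and large $\epsilon$. The system thus does not magnetize when $\ln\beta\le(\ell/4)\ln\epsilon$, and Theorem~\ref{T2} is proved.

Sec.~\ref{model} gave $\ln\beta_c$ of order $\epsilon$ in mean-field theory. At strong disorder, that approximation therefore overestimates the critical temperature in $d=2$ and underestimates it in every $d\ge3$.

\section{Classical Heisenberg model in a random field}
\label{heis}

For $n=3$, rotations about the field axis remain a symmetry, and $s_i=(\cos\theta_i,\sin\theta_i)$.

\begin{theorem}\label{T3}
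Let $n=3$ and $\PP(|h|<4d)>0$, and let $\beta$ be sufficiently large. If $d\ge3$, the system magnetizes. If $d=2$, there are $c,C>0$ such that, for all large $|j|$,
\begin{equation}
c|j|^{-C}\le\liminf_{\Lambda\uparrow\Z^2}\Av\av{x_0\cdot x_j}\le\limsup_{\Lambda\uparrow\Z^2}\Av\av{x_0\cdot x_j}\le C|j|^{-c}.
\end{equation}
\end{theorem}

Together with Theorem~\ref{T1}(b), this shows that the criterion is also exact for Heisenberg spins in $d\ge3$.

\begin{proof}
Consider the XY model with coupling $K$ on Bernoulli site percolation of density $p$. Let $G(j)$ be the disorder average of $\av{\cos(\theta_0-\theta_j)}$ in its infinite-volume state with free boundary conditions. Dario and Garban (Ref.~\cite{DG}, Theorem 1.3) proved the following for $p$ above the site percolation threshold and $K$ sufficiently large: $\inf_jG(j)>0$ if $d\ge3$, and $G(j)\ge c|j|^{-C}$ if $d=2$. Fix such a $p$, apply Lemma~\ref{couple}, and take $\beta$ so large that their theorem holds with $K=\beta\delta^2$.

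Let $d\ge3$, and let $j$ lie outside a cube centered at the origin. Raising all couplings outside the cube to infinity can only increase $\av{\cos(\theta_0-\theta_j)}$. It turns this correlation into the magnetization at the origin with an aligned boundary condition. Hence $\mu(p,K)\ge\inf_jG(j)>0$, and Eq.~(\ref{compare}) proves the claim.

Let $d=2$, and let $0$ and $j$ lie in different blocks. The correlation of the diluted model vanishes unless they belong to the same cluster. If they do, then $r\ge\delta$ on that cluster. Ginibre's inequality therefore gives $\liminf_\Lambda\Av\av{x_0\cdot x_j}\ge\delta^2G(j)$.

For the upper bound, note that $K_{ij}\le\beta$. So $\av{x_0\cdot x_j}$ is at most the correlation of the pure XY model at inverse temperature $\beta$ with an aligned boundary condition. In the infinite-volume limit this is bounded by $C|j|^{-c}$ \cite{MS}.
\end{proof}

\section{Conclusions}

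For the nearest-neighbor XY model in $d\ge2$ and the Heisenberg model in $d\ge3$, a symmetric uniaxial random field allows transverse magnetization at low temperature precisely when $\PP(|h|<4d)>0$. Only the smallest fields matter, and the variance plays no role. In particular, Gaussian disorder never removes the ordered phase. For XY spins it lowers the critical temperature according to $\ln(1/T_c)\asymp\epsilon^{2/d}(\ln\epsilon)^{1-1/d}$. Under the same condition on the field, the two-dimensional Heisenberg model acquires quasi-long-range order.

Two limitations should be noted. For weak Gaussian fields in $d=2,3$, Refs.~\cite{Cr3,CR} give a larger range of temperatures than our argument and show that the magnetization is nearly saturated. We do not improve those estimates, and we do not decide whether $T_c$ stays bounded away from zero as $\epsilon\to0$. For $n\ge4$ we prove only the absence of order above the threshold, because our ordering argument needs Ginibre's inequality for the transverse spins. Both problems deserve further study.

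\appendix

\section{Correlation inequalities and the random-cluster representation}
\label{standard}

Consider Ising or XY spins on a finite graph, with couplings in $[0,\infty]$ and with some spins possibly fixed to $\hat e$. The Griffiths--Ginibre inequalities \cite{Ginibre} concern products of Ising spins and, in the XY case, the functions $\cos(\sum_ik_i\theta_i)$ with integer $k_i$. These observables have nonnegative expectations and nonnegative covariances. Their expectations are thus nondecreasing in each coupling.

For Ising spins, open each bond with $s_i=s_j$ independently with probability $1-e^{-2K_{ij}}$, and identify all sites fixed to $+1$. This is the random-cluster representation \cite{Grimmett}. In it, $\av{s_is_j}=\Prob(i\leftrightarrow j)$, and $\av{s_i}$ is the probability that $i$ is connected to the fixed sites. Given the other bonds, $\av{ij}$ is open with probability between $\tanh K_{ij}$ and $1-e^{-2K_{ij}}$. In particular, the open bonds dominate independent bonds with parameters $\tanh K_{ij}$.

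\section{Derivation of Eq.~(\ref{gap})}
\label{taylor}

Assume $r_i\le\delta_0$ on $S$. First move each $\phi_i$, $i\in S$, to the nearer of $0$ and $\pi$. Each angle changes by at most $2\delta_0$, so $E$ increases by at most $2D|S|\delta_0=\kappa^2/(16D|S|)$.

Now $y_i=\pm1$ on $S$. Choose $u\in[0,1]^S$ with $q(u)\le-\kappa$. For $0\le t\le1$, replace $(r_i,y_i)=(0,y_i)$ by $(\sin tu_i,\,y_i\cos tu_i)$. Up to a constant, the energy becomes
\[
\psi(t)-\sum_{i\in S}\ \sum_{j\sim i,\,j\notin S}r_j\sin tu_i\ \le\ \psi(t),
\]
with equality at $t=0$, where
\[
\psi(t)=-\sum_{\av{ij}\subset S}y_iy_j\cos\big(t(u_i-y_iy_ju_j)\big)-\sum_{i\in S}y_i\Big(h_i+\sum_{j\sim i,\,j\notin S}y_j\Big)\cos tu_i .
\]
The function $\psi$ is even, $\psi''(0)=q(u)$, and $|\psi''''|\le(16d+D)|S|\le9D|S|$. Taking $t^2=\kappa/(2D|S|)$, we find
\[
\psi(t)-\psi(0)\le-\frac{\kappa t^2}2+\frac{9D|S|t^4}{24}\le-\frac{\kappa t^2}4=-\frac{\kappa^2}{8D|S|}.
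\]
The two steps together lower $E$ by at least $\kappa^2/(16D|S|)\ge\delta_0$.

\end{document}
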